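# Sign rank versus VC dimension: the exact order in dimension two and a new exponent in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f(N,d)$ be the maximum sign rank of an $N\times N$ matrix of VC dimension at most $d$. We prove that $f(N,2)=\Theta(\sqrt N)$. We raise the lower bound on $f(N,3)$ from $\Omega(N^{8/15}/\log N)$ to $\Omega(N^{4/7})$, using an algebraic construction in characteristic two. For every $d\ge4$ we improve the known lower bound by a factor of $\log N$. We also show that the Desarguesian projective plane of prime order with $N$ points has sign rank $\Theta(N^{1/4})$, which answers a question of Alon, Moran and Yehudayoff for these planes. The same method shows that Forster's bound is tight up to a constant factor for Sylvester–Hadamard matrices.

## 1. Introduction

We identify a $0/1$ matrix $A$ with the sign matrix $2A-J$, where $J$ is the all-ones matrix. The *sign rank* $\operatorname{srank}(A)$ is the least rank of a real matrix that is positive on the ones of $A$ and negative on its zeros. A set of columns is *shattered* if every $0/1$ pattern on it occurs in some row. The *VC dimension* is the largest size of a shattered set.

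Let $f(N,d)$ be the maximum sign rank of an $N\times N$ matrix of VC dimension at most $d$. Duplicating a row or a column changes neither parameter, so $f$ is nondecreasing in $N$.

### Previous results

Improving on Ben-David, Eiron and Simon [3], Alon, Moran and Yehudayoff [2] proved
$$f(N,2)=\Omega\Big(\frac{N^{1/2}}{\log N}\Big),\qquad f(N,3)=\Omega\Big(\frac{N^{8/15}}{\log N}\Big),\qquad f(N,4)=\Omega\Big(\frac{N^{2/3}}{\log N}\Big).$$
For fixed $d\ge5$ they proved $f(N,d)=\Omega(N^{1-\alpha_d}/\log N)$, where
$$\alpha_d=\frac{d^2+5d+2}{d^3+2d^2+3d}.$$
Their analysis of Welzl's algorithm gives an absolute constant $C$ such that
$$f(N,d)\le C N^{1-1/d}\qquad\text{for all } N \text{ and all } d\ge2. \tag{1}$$
They conjectured that (1) is tight up to logarithmic factors.

Janzer and Pohoata [9] later ran the underlying probabilistic construction with a larger forbidden graph, in their work on the Zarankiewicz problem. Inserted into the argument of [2], their construction replaces $\alpha_d$ by
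$$\gamma_d=\min\{\alpha_d,\beta_d\},\qquad \beta_d=\frac{d^3+3d^2+14d+6}{d^4+d^3+5d^2+11d}.$$
This is an improvement for $d\ge12$, and we count it as known. I know of no other improvements. The bound for $d=2$ is quoted with its logarithmic loss in the recent paper [4].

### New results

**Theorem 1.** There is an absolute constant $c>0$ such that the following hold for all $N$.

* (a) $f(N,2)\ge cN^{1/2}$. Hence $f(N,2)=\Theta(\sqrt N)$.
* (b) $f(N,3)\ge cN^{4/7}$.
* (c) $f(N,4)\ge cN^{2/3}$.
* (d) $f(N,d)\ge cN^{1-\gamma_d}$ for every $d\ge5$.

| $d$ | previous lower bound | Theorem 1 | upper bound (1) |
|---|---|---|---|
| $2$ | $N^{1/2}/\log N$ | $N^{1/2}$ | $N^{1/2}$ |
| $3$ | $N^{8/15}/\log N$ | $N^{4/7}$ | $N^{2/3}$ |
| $4$ | $N^{2/3}/\log N$ | $N^{2/3}$ | $N^{3/4}$ |
| $\ge5$ | $N^{1-\gamma_d}/\log N$ | $N^{1-\gamma_d}$ | $N^{1-1/d}$ |

Part (a) closes the gap for $d=2$, and part (b) is a polynomial improvement. For fixed $d\ge4$ the gain is only a logarithmic factor. The conjecture of [2] remains open for fixed $d\ge3$. Since $c$ does not depend on $d$, we do obtain the exact order for growing $d$.

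**Corollary 2.** If $d\ge\max\{5,\sqrt{\log_2N}\}$, then $f(N,d)=\Theta(N^{1-1/d})$, with absolute constants.

Our second theorem concerns the explicit examples of [2]. Let $P_{d,q}$ be the point–hyperplane incidence matrix of $d$-dimensional projective space over $\mathbb F_q$, where $d\ge2$ and $q\ge3$. It has $N=\Theta(q^d)$ rows and VC dimension $d$. It is shown in [2] that
$$q^{(d-1)/2}\le\operatorname{srank}(P_{d,q})\le O(q^{d-1}). \tag{2}$$
For planes this leaves the range from $N^{1/4}$ to $N^{1/2}$, and [2] asks for the correct order.

Similarly, let $H_N$ be the Sylvester–Hadamard matrix of order $N=4^k$. Forster [6] proved $\operatorname{srank}(H_N)\ge\sqrt N$. The upper bound recorded in [2], following Forster and Simon [7], is $N^{\log 3/\log4}\approx N^{0.79}$.

**Theorem 3.**

* (a) If $d$ is odd or $q$ is prime, then
$$\operatorname{srank}(P_{d,q})=\Theta\big(q^{(d-1)/2}\big)=\Theta\big(N^{\frac12-\frac1{2d}}\big),$$
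with absolute constants. In particular, the projective plane over a prime field has sign rank $\Theta(N^{1/4})$.
* (b) For $N=4^k$ we have $\sqrt N\le\operatorname{srank}(H_N)\le2\sqrt N-1$.

## 2. Counting without the logarithm

For $0/1$ matrices, write $A\le B$ if $A$ is obtained from $B$ by changing some ones to zeros. As in [1, 2, 3], we bound sign rank from below by counting sign patterns of polynomials.

**Warren's theorem** [13]. *Let $m\ge\ell$, and let $g_1,\dots,g_m$ be real polynomials of degree at most $k$ in $\ell$ variables. Then $(\operatorname{sign} g_1,\dots,\operatorname{sign} g_m)$ takes at most $(4\mathrm ekm/\ell)^\ell$ values in $\{\pm1\}^m$.*

In [2] this is applied to all $N^2$ entries of a matrix. Applying it only to the entries that vary removes the logarithm.

**Lemma 4.** If $B$ is an $N\times N$ matrix with $m$ ones, then some $A\le B$ has $\operatorname{srank}(A)>m/(16N)$.

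*Proof.* Let $r\ge1$ be the maximum sign rank of a matrix $A\le B$. Put $\ell=2Nr$ and $x=m/\ell$. Suppose for a contradiction that $x\ge8$.

Every $A\le B$ is the sign pattern of a matrix $(\langle U_i,V_j\rangle)_{i,j}$ with $U_i,V_j\in\mathbb R^r$. Consider the $m$ expressions $\langle U_i,V_j\rangle$ with $B_{ij}=1$. They are quadratic polynomials in the $\ell$ coordinates of these vectors. As $A$ varies, they take all $2^m$ sign patterns.

Warren's theorem gives $2^{x\ell}\le(8\mathrm ex)^\ell$, that is, $2^x/x\le8\mathrm e$. But $2^x/x\ge32>8\mathrm e$ for $x\ge8$. Hence $x<8$, which is the claim. ∎

It therefore suffices to find matrices $B$ with many ones such that every $A\le B$ has small VC dimension.

Let $\Gamma_{d,h}$ be the matrix with $d+1$ columns whose rows are all the $0/1$ vectors with at most $h$ zeros, each appearing once. A *copy* of $\Gamma_{d,h}$ in $B$ is an injection of rows to rows and of columns to columns that sends ones to ones. No condition is imposed on the zeros.

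If some $A\le B$ shatters $d+1$ columns, then different patterns occur in different rows, and these rows give a copy of $\Gamma_{d,h}$ in $B$. Thus:

**Observation 5.** If $B$ has no copy of $\Gamma_{d,h}$ for some $h$, then every $A\le B$ has VC dimension at most $d$.

## 3. VC dimension three

The probabilistic construction of [2] gives a matrix with $\Omega(N^{23/15})$ ones and no copy of $\Gamma_{3,1}$. We construct one with $N^{11/7}$ ones.

### 3.1 An additive group with unique factorization

Let $q\ge 2$ be a power of $2$ and let $F=\mathbb F_{q^4}$. Choose $\theta\in F$ of degree $4$ over $\mathbb F_q$, and define
$$K=\{z\theta+z^2:\ z\in\mathbb F_q\}.$$
The map $z\mapsto z\theta+z^2$ is additive because the characteristic is $2$. It is injective because $1$ and $\theta$ are linearly independent over $\mathbb F_q$. So $K$ is an additive subgroup of $F$ of order $q$.

This is one of the Sidon spaces constructed by Roth, Raviv and Tamo [11]. We include the proof of the property we need.

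**Lemma 6.** If $k_1k_2k_3=k'_1k'_2k'_3$ with all six factors in $K\setminus\{0\}$, then $\{k_1,k_2,k_3\}=\{k_1',k_2',k_3'\}$ as multisets.

*Proof.* Write $k_i=z_i(\theta+z_i)$ and $k_i'=z_i'(\theta+z_i')$, with $z_i,z_i'\in\mathbb F_q\setminus\{0\}$. The cubic polynomials
$$\prod_{i=1}^3z_i(T+z_i)\qquad\text{and}\qquad\prod_{i=1}^3z_i'(T+z_i')$$
lie in $\mathbb F_q[T]$ and agree at $\theta$. Since $\theta$ has degree $4$, they are equal. Their multisets of roots, $\{z_1,z_2,z_3\}$ and $\{z_1',z_2',z_3'\}$, therefore coincide. ∎

### 3.2 The matrix

Let $\pi:F\to F/K$ be the quotient map of additive groups. Let $B_q$ be the $0/1$ matrix with rows and columns indexed by $F\times(F/K)$ in which
$$B_q\big((u,a),(v,b)\big)=1\iff \pi(uv)=a+b .$$
Quotients of an affine plane of this kind go back to Füredi [8] and to Lazebnik and Mubayi [10]. What matters here is the choice of $K$.

There are $q^4\cdot q^3=q^7$ rows and equally many columns. Given a row $(u,a)$, each $v\in F$ determines exactly one $b$ for which the entry is $1$. Hence $B_q$ has $q^{11}$ ones.

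**Proposition 7.** The matrix $B_q$ contains no copy of $\Gamma_{3,1}$.

*Proof.* A copy consists of distinct rows $(u_i,a_i)$, $0\le i\le4$, and distinct columns $(v_j,b_j)$, $1\le j\le4$, such that
$$\pi(u_iv_j)=a_i+b_j\qquad\text{whenever } i\ne j. \tag{3}$$
Here row $0$ is the all-ones row of $\Gamma_{3,1}$.

*Step 1: the first coordinates are distinct.* If $v_j=v_l$, then (3) with $i=0$ gives $b_j=b_l$, so $j=l$. If $u_i=u_{i'}$, choose $j\in\{1,2,3,4\}\setminus\{i,i'\}$. Then (3) gives $a_i=a_{i'}$, so $i=i'$.

Put $t_i=u_i+u_0$ for $1\le i\le4$, and put $w_{jl}=v_j+v_l$. The $t_i$ are distinct and nonzero, and $w_{jl}\ne0$ for $j\ne l$.

*Step 2: products in $K$.* Let $i,j,l\in\{1,2,3,4\}$ be distinct. Adding the four equations (3) for rows $0,i$ and columns $j,l$ gives $\pi(t_iw_{jl})=0$. Thus
$$t_iw_{jl}\in K\setminus\{0\}. \tag{4}$$

*Step 3: unique factorization.* Let $(l,m)$ be either $(3,4)$ or $(4,3)$. Consider the identity
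$$(t_1w_{2m})(t_2w_{lm})(t_lw_{1m})=(t_2w_{1m})(t_lw_{2m})(t_1w_{lm}).$$
By (4), all six factors lie in $K\setminus\{0\}$. By Lemma 6, $t_1w_{2m}$ equals one of the three factors on the right. It is not $t_lw_{2m}$, since $t_1\ne t_l$. It is not $t_1w_{lm}$, since $v_2\ne v_l$. So it equals $t_2w_{1m}$.

Taking $m=3$ and $m=4$, we obtain
$$t_1(v_2+v_3)=t_2(v_1+v_3),\qquad t_1(v_2+v_4)=t_2(v_1+v_4).$$
In characteristic $2$, the sum of these equations is $t_1(v_3+v_4)=t_2(v_3+v_4)$. Since $v_3\ne v_4$, we get $t_1=t_2$, a contradiction. ∎

**Proof of Theorem 1(b).** By Proposition 7 and Observation 5, every $A\le B_q$ has VC dimension at most $3$. Lemma 4 gives
$$f(q^7,3)>\frac{q^{11}}{16q^7}=\frac{q^4}{16}.$$
For $N\ge2^7$, let $q$ be the largest power of $2$ with $q^7\le N$. Then $q>N^{1/7}/2$, so
$$f(N,3)\ge N^{4/7}/256 .$$
For smaller $N$ this holds because $f\ge1$. ∎

**Remark.** The matrix $B_q$ also has no $3\times3$ all-ones submatrix. As in Steps 1 and 2, such a submatrix would give nonzero $t\ne t'$ and nonzero $w\ne w'$ with $tw,tw',t'w,t'w'\in K$. The identity $(tw)(t'w')=(tw')(t'w)$, multiplied by any nonzero element of $K$, then contradicts Lemma 6. So there are $K_{3,3}$-free bipartite graphs on $N+N$ vertices with VC dimension at most $3$ and $\Omega(N^{11/7})$ edges. The upper bound of Janzer and Pohoata [9] for this problem is $o(N^{5/3})$.

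## 4. The other dimensions

Here we apply Lemma 4 to the constructions used in [2] and [9]. Bounded values of $N$ are absorbed into the constant $c$.

**Proof of Theorem 1(a).** Let $q\ge2$ be a power of $2$. Index the rows and columns of $B$ by $\mathbb F_q^2$, with a one at $((u,a),(v,b))$ exactly when $uv=a+b$. This matrix has $q^3$ ones. It has no $2\times2$ all-ones submatrix, because two distinct lines meet in at most one point.

Three shattered columns would produce such a submatrix, so every $A\le B$ has VC dimension at most $2$. Lemma 4 gives $f(q^2,2)>q/16$. Choosing $\sqrt N/2<q\le\sqrt N$ gives $f(N,2)\ge\sqrt N/32$. The matching upper bound is (1). ∎

**Proof of Theorem 1(c).** For each odd prime $p$, Brown [5] constructed a $K_{3,3}$-free graph on $p^3$ vertices that is regular of degree $p^2-p$. Its adjacency matrix $B$ has no $3\times3$ all-ones submatrix.

If five columns are shattered, then at least four rows have ones in any given three of them. So every $A\le B$ has VC dimension at most $4$. Lemma 4 gives $f(p^3,4)>(p^2-p)/16$, and Bertrand's postulate finishes the proof. ∎

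**Proof of Theorem 1(d).** Let $h\in\{2,3\}$. Let $v$ be the total number of rows and columns of $\Gamma_{d,h}$, and let $e$ be its number of ones:
$$v=d+1+\sum_{i=0}^h\binom{d+1}i,\qquad e=\sum_{i=0}^h(d+1-i)\binom{d+1}i .$$
Put $\rho=(v-2)/(e-1)$. Expanding the sums gives $\rho=\alpha_d$ for $h=2$ and $\rho=\beta_d$ for $h=3$.

Make each entry of an $N\times N$ matrix equal to $1$ independently with probability $p=\frac12N^{-\rho}$. The expected number of ones is $N^2p$. The expected number of copies of $\Gamma_{d,h}$ is at most
$$N^vp^e=2^{1-e}N^2p\le\tfrac12N^2p .$$
So in some outcome the number of ones exceeds the number of copies by at least $\frac12N^2p$. Deleting a one from every copy leaves a matrix with no copy and at least $\frac14N^{2-\rho}$ ones. Observation 5 and Lemma 4 give $f(N,d)\ge N^{1-\rho}/64$. ∎

**Proof of Corollary 2.** For $d\ge5$,
$$\beta_d-\frac1d=\frac{2d^2+9d-5}{d^4+d^3+5d^2+11d}\le\frac4{d^2}.$$
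If $d^2\ge\log_2N$, then $N^{-4/d^2}\ge1/16$. Hence $f(N,d)\ge N^{1-1/d}/1024$. Now use (1). ∎

## 5. Projective spaces and Hadamard matrices

Splitting a matrix into $m^2$ blocks of sign rank at most $r$ trivially bounds its sign rank by $m^2r$. The next lemma replaces $m^2$ by $2m-1$. Its quadratic weights are in the spirit of Strassen's degeneration of the matrix multiplication tensor [12].

**Lemma 8 (block lemma).** Partition the rows of $A$ into $X_1,\dots,X_m$ and its columns into $Y_1,\dots,Y_m$, allowing empty parts. If every block $X_i\times Y_j$ has sign rank at most $r$, then
$$\operatorname{srank}(A)\le(2m-1)r.$$

*Proof.* For each block $X_i\times Y_j$, choose vectors $a_{x,j}\in\mathbb R^r$ for $x\in X_i$ and $b_{y,i}\in\mathbb R^r$ for $y\in Y_j$, so that $\langle a_{x,j},b_{y,i}\rangle$ is nonzero and has the sign prescribed by $A_{xy}$. Set $a_{x,s}=b_{y,s}=0$ for $s\notin\{1,\dots,m\}$.

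For $\lambda>1$, $x\in X_i$ and $y\in Y_j$, define
$$R_{xy}=\sum_{t=-(m-1)}^{m-1}\big\langle\lambda^{2ti-t^2}a_{x,\,i-t},\ \lambda^{-2tj}b_{y,\,j+t}\big\rangle .$$
For fixed $t$, the first vector depends only on $x$ and the second only on $y$. Hence $\operatorname{rank}R\le(2m-1)r$.

Completing the square gives
$$\lambda^{-(i-j)^2}R_{xy}=\sum_t\lambda^{-(t-(i-j))^2}\langle a_{x,\,i-t},\,b_{y,\,j+t}\rangle .$$
The term $t=i-j$ equals $\langle a_{x,j},b_{y,i}\rangle$, and all other terms tend to $0$ as $\lambda\to\infty$. There are finitely many entries, so for large $\lambda$ every entry of $R$ has the prescribed sign. ∎

**Proof of Theorem 3(b).** The entries of $H_N$ are $(-1)^{x'\cdot y'+x''\cdot y''}$, where the row is $(x',x'')$, the column is $(y',y'')$, and $x',x'',y',y''\in\mathbb F_2^k$. Partition the rows by $x'$ and the columns by $y''$.

On each block, the entry is a function of $y'$ times a function of $x''$, so the block has rank $1$. Lemma 8 with $m=\sqrt N$ and $r=1$ gives the upper bound. The lower bound is Forster's. ∎

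**Proof of Theorem 3(a).** By (2), only the upper bound is needed. Represent each point by a vector $x\in\mathbb F_q^{d+1}$ and each hyperplane by a vector $y\in\mathbb F_q^{d+1}$. Incidence means $x\cdot y=0$.

*Case 1: $d=2s+1$ is odd.* Write $x=(x',x'')$ and $y=(y',y'')$, with all four parts in $\mathbb F_q^{s+1}$. Partition the points by the span of $x'$ and the hyperplanes by the span of $y''$. Each partition has at most
$$1+(1+q+\dots+q^s)\le2q^s$$
classes. Rescale the representatives so that $x'$ is constant on each class of points and $y''$ is constant on each class of hyperplanes.

On a block, incidence reads $x''\cdot y''=-x'\cdot y'$. The left side depends only on the point and the right side only on the hyperplane. Label the elements of $\mathbb F_q$ by distinct integers, and call the labels of the two sides $g(x)$ and $h(y)$. The matrix
$$\tfrac12-\big(g(x)-h(y)\big)^2$$
has rank at most $3$ and has the signs required on the block. Lemma 8 gives $\operatorname{srank}(P_{d,q})\le12q^{s}=12q^{(d-1)/2}$.

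*Case 2: $d=2s+2$ is even and $q$ is prime.* Write $x=(x',x'',\xi)$ and $y=(y',y'',\eta)$, with $x',x'',y',y''\in\mathbb F_q^{s+1}$. Partition and rescale as in Case 1.

Regard $\xi$ and $\eta$ as integers in $[0,q)$, and let $L=\lceil\sqrt q\,\rceil$. Write
$$\xi=L\xi_1+\xi_0,\qquad\eta=L\eta_1+\eta_0,\qquad 0\le\xi_0,\xi_1,\eta_0,\eta_1<L.$$
Refine the partition of the points by $\xi_1$ and that of the hyperplanes by $\eta_1$. Each partition now has at most $2q^sL\le4q^{(d-1)/2}$ classes.

We have
$$x\cdot y\equiv\xi_0\eta_0+\big(x''\cdot y''+L\eta_1\xi_0\big)+\big(x'\cdot y'+L\xi_1\eta\big)\pmod q .$$
On a block, $x',y'',\xi_1,\eta_1$ are constant. So the first bracket depends only on $x$ and the second only on $y$. Let $g(x),h(y)\in\{0,\dots,q-1\}$ be their residues, and define the integer matrix
$$Z_{xy}=\xi_0\eta_0+g(x)+h(y).$$
It has real rank at most $3$. Since $\xi_0\eta_0\le(L-1)^2<q$, its entries lie in $[0,3q)$. Thus incidence is equivalent to $Z_{xy}\in\{0,q,2q\}$, and the matrix
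$$\tfrac12-\big(Z_{xy}(Z_{xy}-q)(Z_{xy}-2q)\big)^2$$
has the signs required on the block.

Write $Z_{xy}=\langle U_x,V_y\rangle$ with $U_x,V_y\in\mathbb R^3$. Each column of the last matrix is a polynomial of degree at most $6$ in the three coordinates of $U_x$. Its rank is therefore at most $\binom93=84$. Lemma 8 gives
$$\operatorname{srank}(P_{d,q})\le672\,q^{(d-1)/2}.$$

In both cases $q^d\le N\le2q^d$, which gives the statement in terms of $N$. ∎

Theorem 3(a) and Lemma 4 together show that deleting ones is essential in the construction for $d=2$. The projective plane over a prime field has sign rank $\Theta(N^{1/4})$, while deleting a suitable set of its incidences raises the sign rank to $\Theta(N^{1/2})$.

## References

1. N. Alon, P. Frankl, V. Rödl. Geometrical realization of set systems and probabilistic communication complexity. *FOCS* 1985.
2. N. Alon, S. Moran, A. Yehudayoff. Sign rank versus Vapnik–Chervonenkis dimension. *Sbornik: Mathematics* 208 (2017), 1724–1757. arXiv:1503.07648.
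3. S. Ben-David, N. Eiron, H. U. Simon. Limitations of learning via embeddings in Euclidean half spaces. *J. Mach. Learn. Res.* 3 (2002).
4. R. Bindua, H. Hatami, H. Karimi, R. Robere. Lower bounds for approximate sign rank. arXiv:2605.01038.
5. W. G. Brown. On graphs that do not contain a Thomsen graph. *Canad. Math. Bull.* 9 (1966).
6. J. Forster. A linear lower bound on the unbounded error probabilistic communication complexity. *J. Comput. System Sci.* 65 (2002).
7. J. Forster, H. U. Simon. On the smallest possible dimension and the largest possible margin of linear arrangements representing given concept classes. *Theoret. Comput. Sci.* 350 (2006).
8. Z. Füredi. New asymptotics for bipartite Turán numbers. *J. Combin. Theory Ser. A* 75 (1996).
9. O. Janzer, C. Pohoata. On the Zarankiewicz problem for graphs with bounded VC-dimension. arXiv:2009.00130.
10. F. Lazebnik, D. Mubayi. New lower bounds for Ramsey numbers of graphs and hypergraphs. *Adv. in Appl. Math.* 28 (2002).
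11. R. M. Roth, N. Raviv, I. Tamo. Construction of Sidon spaces with applications to coding. arXiv:1705.04560.
12. V. Strassen. Relative bilinear complexity and matrix multiplication. *J. Reine Angew. Math.* 375/376 (1987).
13. H. E. Warren. Lower bounds for approximation by nonlinear manifolds. *Trans. Amer. Math. Soc.* 133 (1968).
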